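\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\OR}{\operatorname{OR}}
\newcommand{\opt}{\operatorname{opt}}

\title[Spaces with bounded order ratio function]{Spaces with bounded order ratio function: hyperbolic graphs and solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F67, 20F69, 90C27}
\keywords{universal travelling salesman problem, hyperbolic space, Assouad--Nagata dimension, polycyclic groups}

\begin{document}

\begin{abstract}
We study metric spaces admitting an order which solves the travelling salesman problem on all finite subsets up to a constant factor. We show that a hyperbolic graph, with no restriction on degrees, has such an order if and only if its asymptotic dimension is finite. Hyperbolicity is not necessary: lamplighter groups, the Baumslag--Solitar groups $BS(p,q)$ with $|p|\ne|q|$ and lattices in Sol also have such orders. For a polycyclic group the best ratio on $k$-point subsets is either bounded or of order $\log k$, and we determine which case occurs. In particular, every order on the plane has at least logarithmic ratio, as conjectured by Bertsimas and Grigni.
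\end{abstract}

\maketitle

\section{Introduction}

Let $(M,d)$ be a metric space with a total order $T$. For a finite subset $X=\{x_1<_T\dots<_Tx_n\}$ put
$$
l_T(X)=d(x_1,x_2)+\dots+d(x_{n-1},x_n),
$$
and let $l_{\opt}(X)$ be the minimum of such sums over all enumerations of $X$.

\begin{definition}[\cite{EM1}]
The \emph{order ratio function} of $(M,T)$ is
$$
\OR_{M,T}(k)=\sup\left\{\frac{l_T(X)}{l_{\opt}(X)}: X\subset M,\ 2\le\#X\le k+1\right\}.
$$
\end{definition}

We say that $M$ has \emph{bounded order ratio} if $\OR_{M,T}$ is bounded for some $T$. When a graph is regarded as a metric space, it is assumed to be connected, and we mean its vertex set with the path metric in which edges have length $1$. Degrees may be infinite.

Erschler and Mitrofanov proved that hyperbolic graphs of bounded degree have bounded order ratio \cite[Theorem B]{EM1}. Their proof passes through an embedding into $\mathbb H^d$, and they point out that the assumption on degrees cannot simply be dropped. We replace it by a necessary and sufficient condition.

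\begin{thmA}[= Thm \ref{thm:hyp}]
A hyperbolic graph has bounded order ratio if and only if its asymptotic dimension is finite.
\end{thmA}

This applies, for example, to curve graphs of surfaces. They are not locally finite, but they are hyperbolic \cite{MM} and have finite asymptotic dimension \cite{BF}.

Both directions hold beyond hyperbolic spaces. For sufficiency, it is enough to have a Lipschitz function along whose level sets one cannot travel efficiently.

\begin{definition}\label{def:height}
Let $M$ be a graph and $h:M\to\R$ a Lipschitz function. Let $f_h(n)$ be the supremum of $d(x_0,x_n)/\rho$ over all $\rho\ge1$ and all sequences $x_0,\dots,x_n$ such that
\begin{equation}\label{eq:horizontal}
d(x_i,x_{i+1})\le\rho\quad\text{and}\quad |h(x_i)-h(x_j)|\le\rho\qquad\text{for all }i,j.
\end{equation}
We call $h$ a \emph{height function} if $f_h(n)=o(n)$.
\end{definition}

In a hyperbolic graph the distance to a base vertex is a height function. The stronger condition that $f_h$ is bounded corresponds to the Lipschitz light maps of Cheeger and Kleiner \cite{CK2}.

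\begin{thmB}[= Thms \ref{thm:necessary} and \ref{thm:sufficient}]
Every metric space with bounded order ratio has finite Assouad--Nagata dimension. Conversely, a graph of finite Assouad--Nagata dimension which admits a height function has bounded order ratio.
\end{thmB}

Finite Assouad--Nagata dimension alone is known to give an order with $\OR_{M,T}(k)=O(\log k)$, see \cite[Theorem I]{EM2}, which builds on Jia et al.\ \cite{Jia}. It is asked in \cite{EM1} whether a finitely generated non-hyperbolic group can have bounded order ratio, and what happens for solvable Baumslag--Solitar groups and for the lamplighter group. Theorem B answers these questions: lamplighter groups over $\Z$ with finite lamps, and all groups $BS(p,q)$ with $|p|\ne|q|$, have bounded order ratio (Corollary \ref{cor:groups}).

We now turn to lower bounds. Platzman and Bartholdi \cite{PB} found an order on the unit square with at most logarithmic ratio. Bertsimas and Grigni \cite{BG} showed that the logarithm is attained for this order, and conjectured that no order does better (see \cite[Conjecture 1.1]{Kr} for the formulation in terms of $\OR$). Eades and Mestre \cite{EaM} proved this for hierarchical orders. For arbitrary orders, Hajiaghayi, Kleinberg and Leighton \cite{HKL} obtained the lower bound $(\log k/\log\log k)^{1/6}$, and Kravaris \cite{Kr} raised the exponent to $1/2$. We prove the conjecture (Corollary \ref{cor:plane}) and extend it to nilpotent groups. Together with Theorem B, this gives a complete answer for polycyclic groups.

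\begin{thmC}[= Thm \ref{thm:lie}]
Let $M$ be a graph quasi-isometric to a connected Lie group, for example a Cayley graph of a virtually polycyclic group.
\begin{enumerate}
\item If the asymptotic cones of $M$ have dimension at most $1$, then $M$ has bounded order ratio.
\item Otherwise every order $T$ satisfies $\OR_{M,T}(k)\ge c_T\log k$ for some $c_T>0$ and all $k$, and some order satisfies $\OR_{M,T}(k)=O(\log k)$.
\end{enumerate}
\end{thmC}

Thus lattices in Sol have bounded order ratio, although they contain $\Z^2$, which does not. As in \cite{Kr}, the constant in the lower bound depends on the order. In $\Z^2$ our bad sets lie in squares of side $O(k)$. In this form the dependence is unavoidable, since Christodoulou and Sgouritsa \cite{CS} ordered the $n\times n$ grid with ratio $O(\log n/\log\log n)$.

\subsection{Plan of the paper}
Section \ref{sec:prelim} fixes notation. In Section \ref{sec:necessary} we use an order with bounded ratio to construct covers of bounded multiplicity. In Section \ref{sec:sufficient} we construct an order which increases along every pair of points where the height function rises steeply, and we show that the remaining pairs contribute little to the length of a path. This proves Theorem B. In Section \ref{sec:lower} we prove the logarithmic lower bound, using a multiple recurrence theorem to find backtracking along straight lines at every scale. Section \ref{sec:applications} contains the proofs of Theorems A and C, further examples and questions.

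\section{Preliminaries and basic properties}\label{sec:prelim}

By the triangle inequality, $l_T(X)\le l_T(Y)$ for $X\subset Y$, and $l_{\opt}(X)$ is at most twice the length of any spanning tree of $X$. A subset $I$ of an ordered set $A$ is \emph{convex in $A$} if it contains every point of $A$ lying between two points of $I$. A \emph{pullback} of an order $T$ under a map $F$ is any order in which $x<y$ whenever $F(x)<_TF(y)$.

The space of binary relations on a set is compact in the product topology. By a \emph{limit} of a directed family of orders, or of partitions, we mean a cluster point in this space. On each finite subset it agrees with arbitrarily late members of the family.

An \emph{$(m,r,D)$-cover} of $M$ is a cover by $m$ families of sets of diameter at most $D$, such that distinct sets of one family are at distance greater than $r$. The space has finite \emph{asymptotic dimension} if there is $m$ such that for every $r>0$ it has an $(m,r,D)$-cover for some $D$. It has finite \emph{Assouad--Nagata dimension} if one can take $D=Kr$ with $K$ independent of $r$. By \cite[Proposition 2.5]{LS} this is equivalent to the following: there are $m,K$ such that for every $r>0$ there is a cover by sets of diameter at most $Kr$ in which every set of diameter at most $r$ meets at most $m$ members. The dimension is then at most $m-1$.

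A sequence $x_0<_T\dots<_Tx_s$ is called a \emph{snake}. Its \emph{width} is the largest distance between two of its points whose indices have the same parity. We use the following fact from \cite[Section 2]{EM1}.

\begin{lemma}\label{le:snake}
We have $\OR_{M,T}(s)\le s$ for all $s$. If $\OR_{M,T}(s)<s$, then there is $E$ such that the diameter of every snake on $s+1$ points is at most $E$ times its width.
\end{lemma}

\begin{definition}
For $A\subset M$ and $\rho>0$, let $J(A,\rho)$ be the supremum of the numbers $p$ for which $A$ contains points
$$
x_1<_Ty_1\le_Tx_2<_Ty_2\le_T\dots\le_Tx_p<_Ty_p
$$
with $d(x_i,y_i)>\rho$ for all $i$. We call the pairs $(x_i,y_i)$ \emph{successive jumps}.
\end{definition}

This definition and the next lemma also apply to pseudometrics.

\begin{lemma}\label{le:pieces}
If $J(A,\rho)$ is finite, then $A$ can be partitioned into at most $J(A,\rho)+1$ sets which are convex in $A$ and have diameter at most $\rho$.
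\end{lemma}

\begin{proof}
The function $x\mapsto J(\{y\in A:y\le_Tx\},\rho)$ on $A$ is non-decreasing, and it takes different values at points more than $\rho$ apart. Take its level sets.
\end{proof}

\section{Bounded order ratio implies finite dimension}\label{sec:necessary}

In this section we assume that $\OR_{M,T}(k)\le C$ for all $k$, and we put $\Lambda=16C$.

\begin{lemma}[Linear bound for the number of jumps]\label{le:linear}
If $A\subset M$ is covered by $n$ sets of diameter at most $r$, then $J(A,\Lambda r)\le\Lambda n$.
\end{lemma}

\begin{proof}
Take $p$ successive jumps in $A$ of length greater than $\Lambda r$, and let $\tau$ be a minimal spanning tree of the set of their endpoints. It has fewer than $2p$ edges. By minimality, two vertices at distance at most $R$ lie in the same component of the forest $\tau_R$ formed by the edges $e$ of length $|e|\le R$. In particular, fewer than $n$ edges are longer than $r$.

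For $R=2^i\Lambda r$, $i\ge1$, let $p_R$ be the number of our jumps with length in $(R/2,R]$. Each of them lies in a component $Y$ of $\tau_R$. The jumps in $Y$ have total length at most $l_T(Y)$, which is at most $2C$ times the length of the edges of this component. Hence $p_R\le4C\sum_{|e|\le R}|e|/R$. For a fixed edge, the sum of $|e|/R$ over the admissible $R$ is at most $2$, and it is at most $1/\Lambda$ if $|e|\le r$. Therefore
$$
p\le4C(2n+2p/\Lambda)=\Lambda n/2+p/2.\qedhere
$$
\end{proof}

\begin{lemma}\label{le:oneset}
Let $\mathcal F$ be a non-empty finite family of non-empty finite sets of diameter at most $r$, and let $A$ be its union. Then some member of $\mathcal F$ is covered by at most $2\Lambda+1$ convex subsets of $A$, each of diameter at most $\Lambda(2\Lambda+3)r$.
\end{lemma}

\begin{proof}
Choose a maximal subfamily $B_1,\dots,B_n$ with pairwise distances greater than $\Lambda r$. The $(\Lambda+1)r$-neighborhoods of these sets cover $A$. By Lemmas \ref{le:linear} and \ref{le:pieces}, $A$ splits into at most $\Lambda n+1$ convex parts of diameter at most $\Lambda(2\Lambda+3)r$.

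List the points of $B_1\cup\dots\cup B_n$ in increasing order, and label each point by the set $B_i$ and by the part which contain it. The first label changes at most $\Lambda n$ times by Lemma \ref{le:linear}, and the second at most $\Lambda n$ times by convexity. So at most $2\Lambda n+1$ pairs of labels occur, and some $B_i$ meets at most $2\Lambda+1$ parts.
\end{proof}

The next lemma uses the standard decomposition of a graph into components of spheres; compare the treatment of cacti in \cite{FP}.

\begin{lemma}\label{le:layers}
Let $H$ be a finite graph with an order on its vertices. Suppose that whenever $a<u<b<v$ and $ab$, $uv$ are edges, $ub$ is also an edge. Then the vertices can be partitioned into classes of diameter at most $33$ in $H$, such that every clique meets at most two classes.
\end{lemma}

\begin{proof}
We may assume that $H$ is connected. We first note the following.

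\smallskip
$(*)$ \emph{Let $ab$ be an edge, $a<b$. A path which has a vertex in $[a,b]$ and a vertex outside $(a,b)$ has a vertex within distance $2$ of both $a$ and $b$.}
\smallskip

Indeed, if the path avoids $a$ and $b$, it has an edge $uv$ with $u\in(a,b)$ and $v\notin[a,b]$. By the assumption, $u$ is adjacent to $a$ or to $b$.

Let $o$ be the least vertex. The classes are the connected components of the subgraphs induced on the spheres around $o$. A clique meets at most two spheres, and at most one class in each.

Let $Y$ be a class in the sphere of radius $k\ge1$, let $x$ and $z$ be its least and greatest vertices, and let $y\in Y$. A geodesic from $y$ to $o$ has an edge $uv$ with $u\in[x,z]$ and $v\notin[x,z]$. The closed interval with ends $u,v$ contains some $w\in\{x,z\}$, and the open interval contains neither $o$ nor the other end of $[x,z]$. Applying $(*)$ to a path from $x$ to $z$ in $Y$, we get $d_H(o,u)\ge k-2$, so $d_H(y,u)\le2$. Applying it to a geodesic from $w$ to $o$, we get a vertex $w'$ on this geodesic with $d_H(w',u)\le2$. Then $d_H(w,w')\le4$, and so $d_H(y,w)\le8$.

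Thus $Y$ lies in the $8$-neighborhood of $\{x,z\}$. As $Y$ is connected, $d_H(x,z)\le17$, and the diameter of $Y$ is at most $33$.
\end{proof}

\begin{thm}\label{thm:necessary}
If $\OR_{M,T}(k)\le C$ for all $k$, then the Assouad--Nagata dimension of $M$ is at most $64C+1$.
\end{thm}

\begin{proof}
Fix $r>0$ and put $D=\Lambda(2\Lambda+3)r$. We find a partition of $M$ into classes of diameter at most $33D$ such that a set of diameter at most $r$ meets at most $4\Lambda+2$ classes. Both properties pass to limits, so we may assume that $M$ is finite.

Start with the family of all non-empty subsets of diameter at most $r$, and repeatedly remove the member given by Lemma \ref{le:oneset}. Number the sets $B_1,B_2,\dots$ in the reverse order of removal, and put $A_i=B_1\cup\dots\cup B_i$. Then $B_i$ is covered by at most $2\Lambda+1$ convex subsets of $A_i$ of diameter at most $D$. Call them \emph{blocks of stage $i$}. Let $H$ be the graph in which two points of $M$ are adjacent if they lie in a common block.

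Suppose that $a<u<b<v$, that $a,b$ lie in a block of stage $i$, and that $u,v$ lie in a block of stage $j$. If $i\ge j$, then $u\in A_i$, so $u$ lies in the first block by convexity. If $j\ge i$, then $b$ lies in the second block for the same reason. In both cases $ub$ is an edge, so Lemma \ref{le:layers} applies. Edges of $H$ have length at most $D$ in $M$, and blocks are cliques. Hence the partition from that lemma is as required.
\end{proof}

\section{Graphs with a height function}\label{sec:sufficient}

In this section $M$ is a graph with a height function $h$. We divide $h$ by a Lipschitz constant and take the integer part. This multiplies $f_h$ by at most a constant, so we may assume that $h$ is integer-valued and $1$-Lipschitz. We write $f=f_h$. This function is non-decreasing, since points in \eqref{eq:horizontal} may repeat.

\subsection{Construction of the order}
As in \cite{Jia,EM2}, the order comes from a sequence of nested partitions. The additional requirement is property (a) below.

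\begin{prop}\label{prop:order}
Suppose that $M$ has finite Assouad--Nagata dimension, and let $0<\eta\le1$. There are constants $\lambda>1$ and $N$, an order $T$, and partitions $\mathcal P_0,\mathcal P_1,\dots$ of $M$ such that:
\begin{enumerate}
\item[(a)] if $h(y)-h(x)\ge\eta\,d(x,y)$, then $x\le_Ty$;
\item[(b)] the members of $\mathcal P_j$ are convex and have diameter at most $\lambda^j$;
\item[(c)] a set of diameter at most $\lambda^{j-1}$ meets at most $N$ members of $\mathcal P_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M$ have an $(m,r,Kr)$-cover for every $r$. As $f(n)=o(n)$, there is an integer $q\ge4$ with
\begin{equation}\label{eq:q}
9(K+1)\,f\big((m+1)(q+6)\big)\le q/2.
\end{equation}
Put $\lambda=q+2$ and $\varepsilon=\eta/\lambda$. Call a pair $(x,y)$ an \emph{ascent} if $h(y)-h(x)\ge\eta\,d(x,y)$. Ascents form a partial order.

We construct symmetric sets of pairs $\emptyset=S_0\subset S_1\subset\cdots$. Write $x\preceq_jy$ if one can pass from $x$ to $y$ by finitely many steps, each of which is an ascent or belongs to $S_j$. We require that
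\begin{equation}\label{eq:cone}
x\preceq_jy\quad\Longrightarrow\quad\varepsilon\,d(x,y)\le h(y)-h(x)+\varepsilon\lambda^j.
\end{equation}
This holds for $j=0$. It implies that $d(x,y)\le\lambda^j$ if $x\preceq_jy\preceq_jx$, and in particular if $(x,y)\in S_j$.

\smallskip
\emph{Definition of $S_{j+1}$.} Put $\rho=\lambda^j$ and $t=\varepsilon\rho$. Take an $(m,9\rho,9K\rho)$-cover, and let $V_i$ be the union of its $i$-th family. Put
$$
u_0=h,\qquad u_i=h+\varepsilon\min\{d(\cdot,V_i),4\rho\}\quad(1\le i\le m).
$$
By \eqref{eq:cone}, $x\preceq_jy$ implies $u_i(x)\le u_i(y)+t$. So the integers
$$
a_i(y)=\max\{\lfloor u_i(x)/t\rfloor:x\preceq_jy\}\qquad(0\le i\le m)
$$
are well defined, and
\begin{equation}\label{eq:labels}
u_i-t<ta_i\le u_i+t.
\end{equation}
Since $0\le u_i-u_0\le4t$, we have $-1\le a_i-a_0\le5$. Let $S_{j+1}$ consist of the pairs $(x,y)$ with $d(x,y)\le\rho$ and $a_i(x)=a_i(y)$ for all $i$. Each $a_i$ is non-decreasing for $\preceq_j$. It follows that $S_j\subset S_{j+1}$, and that each $a_i$ is non-decreasing for $\preceq_{j+1}$.

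\smallskip
\emph{Proof of \eqref{eq:cone} for $j+1$.} Take a sequence from $x$ to $y$ whose steps are ascents or belong to $S_{j+1}$, and let $D=a_0(y)-a_0(x)$. Cut it into maximal \emph{stretches} on which $\lfloor a_0/q\rfloor$ is constant. There are at most $D/q+2$ of them.

By \eqref{eq:labels}, on a stretch $h$ varies by at most $(q+1)t\le\eta\rho$. So all steps within a stretch have length at most $\rho$. Each $a_i$ is monotone and takes at most $q+6$ values there. Hence the stretch consists of at most $(m+1)(q+6)$ \emph{runs} on which all the $a_i$ are constant.

Consider a run, and choose $i\ge1$ such that its first point lies in $V_i$. By \eqref{eq:labels}, $u_i-u_0$ varies by less than $4t$ on the run, so all its points are at distance less than $4\rho$ from $V_i$. The steps are at most $\rho$, and distinct sets of the $i$-th family are more than $9\rho$ apart. So the run stays within $4\rho$ of a single set of this family, and its diameter is at most $(9K+8)\rho$.

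The first points of the runs, followed by the last point of the stretch, therefore satisfy \eqref{eq:horizontal} with $9(K+1)\rho$ in place of $\rho$. By \eqref{eq:q}, the ends of a stretch are at distance at most $q\rho/2$.

A step between two stretches increases $a_0$ by some $b\ge1$. It is therefore an ascent, of length at most $(b+2)t/\eta\le3b\rho/\lambda\le b\rho/2$. Altogether,
$$
d(x,y)\le D\rho/2+(D/q+2)\,q\rho/2=(D+q)\rho.
$$
By \eqref{eq:labels}, $Dt\le h(y)-h(x)+2t$. Thus $\varepsilon\,d(x,y)\le h(y)-h(x)+\lambda t$, which is \eqref{eq:cone} for $j+1$.

\smallskip
\emph{The partitions and the order.} Let $\mathcal P_j$ consist of the classes of the relation $x\preceq_jy\preceq_jx$. These partitions are nested, $\mathcal P_0$ consists of points, and the diameter bound in (b) holds. On a set of diameter at most $\lambda^j$, each of the functions $a_i$ defining $S_{j+1}$ takes at most $2/\varepsilon+3$ values. Two points of this set with the same values form a pair in $S_{j+1}$. This gives (c), with $N=(2/\varepsilon+3)^{m+1}$.

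The relation $\preceq_j$ induces a partial order on $\mathcal P_j$. Extend it to a total order. Let $T_n$ be the lexicographic order on $M$ which compares first the classes of two points in $\mathcal P_n$, then those in $\mathcal P_{n-1}$, and so on. It satisfies (a), and the members of $\mathcal P_0,\dots,\mathcal P_n$ are convex for it. Take for $T$ a limit of the $T_n$.
\end{proof}

\subsection{Nearly horizontal pairs on a path}
We now show that a path contains few nearly horizontal pairs, when all scales are counted together. The estimates are in the spirit of the sums over scales in Jones' travelling salesman theorem \cite{Jo}.

Fix a power of two $Q\ge2$ with $f(3Q)<Q/4$. Let $w_0,\dots,w_L$, $L\ge1$, be a walk along edges of $M$, and let $X$ be its set of vertices. The letter $a$ will range over the numbers $1,2,4,\dots$ not exceeding $L$. A set is \emph{$\rho$-separated} if its pairwise distances are at least $\rho$. Let $\nu(E,\rho)$ be the largest cardinality of a $\rho$-separated subset of $E$. Constants in $O(L)$ do not depend on the walk.

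Call $x\in X$ \emph{$a$-regular} if for every integer $s$ with $|s-h(x)|\le2a$ there is a point of $X$ of height $s$ within distance $Qa$ of $x$. Let $\Sigma_a$ be the set of the other points of $X$.

\begin{lemma}\label{le:singular}
$\sum_aa\,\nu(\Sigma_a,4Qa)=O(L)$.
\end{lemma}

\begin{proof}
Let $Z_a\subset\Sigma_a$ be $4Qa$-separated. At most two of its points are within $Qa$ of $w_0$ or $w_L$. They contribute at most $4L$ to the sum, and we discard them. For each remaining $x\in Z_a$ fix a time when the walk is at $x$. Follow the walk from this time in both directions, stopping as soon as the distance from $x$ equals $Qa$ or the height differs from $h(x)$ by $2a$. We obtain a closed time interval $I_x$. For fixed $a$ these intervals are disjoint.

Call $x$ \emph{flat} if at an end of $I_x$ the walk is at distance $Qa$ from $x$, and \emph{turning} otherwise.

\smallskip
\emph{Turning points.} As $x$ is not $a$-regular, both ends of $I_x$ have the same height. Suppose that it is $h(x)+2a$. Let $s_0\le h(x)$ be the minimal height on $I_x$, and fix a time when it is attained. For each of the $a$ integers $s\in[s_0+a,s_0+2a)$, take the maximal time interval around this time on which the height is less than $s$. It lies in $I_x$, and the walk enters it by a step from height $s$ to height $s-1$. This step determines $s$, the interval and $s_0$, hence also $a$ and $x$. If the ends of $I_x$ have height $h(x)-2a$, we use upward steps in the same way. Thus $\sum_aa\,\#\{\text{turning }x\in Z_a\}\le L$.

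\smallskip
\emph{Flat points.} Let $V(\rho)$ be the maximum of $\sum(d(w_i,w_j)-\rho)$ over all families, possibly empty, of time intervals $[i,j]$ with disjoint interiors. Then $0\le V(\rho)\le L$. We claim that
\begin{equation}\label{eq:V}
a\,\#\{\text{flat }x\in Z_a\}\le V(2a)-V(2Qa).
\end{equation}
The right-hand sides sum to at most $L\log_2Q$, so this will prove the lemma.

Take an optimal family for $V(2Qa)$ in which all terms are positive. The image of $I_x$ has diameter at most $2Qa$, so no interval of the family is contained in an $I_x$. Evaluate the sum with $\rho=2a$, which does not decrease it, and modify the family for each flat $x$ in turn.

First remove the interior of $I_x$. This either shortens at most two intervals or splits one interval in two, so the sum decreases by at most $4Qa$. Next move from $x$ to the end of $I_x$ at distance $Qa$. Mark the starting time, and then each first time when the walk is at distance $4a$ from the previously marked point. Suppose that this produces $n$ intervals. The marked points and the end of $I_x$ satisfy \eqref{eq:horizontal} with $\rho=4a$. So $f(n+1)\ge Q/4$, and $n\ge3Q$. Adding these $n$ intervals to the family increases the sum by $2an\ge6Qa$. This proves \eqref{eq:V}.
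\end{proof}

For a power of two $\Lambda\ge4Q$, let $R_a^\Lambda$ be the set of $a$-regular points $x$ for which there is an $a$-regular point $y$ with
\begin{equation}\label{eq:partner}
|h(x)-h(y)|\le a,\qquad4Qa\le d(x,y)\le\Lambda a.
\end{equation}

\begin{lemma}\label{le:regular}
For fixed $\Lambda$ we have $\sum_aa\,\nu(R_a^\Lambda,4Qa)=O(L)$.
\end{lemma}

\begin{proof}
Let $Z_a\subset R_a^\Lambda$ be $4Qa$-separated. For $s\in\Z$ put $X_s=X\cap h^{-1}(s)$. Take a $4\Lambda a$-separated set $Y\subset X_s$ of largest cardinality, and extend it to a maximal $Qa$-separated set $Y'\subset X_s$.

Let $x\in Z_a$ satisfy $|h(x)-s|\le a$, and choose an $a$-regular $y$ as in \eqref{eq:partner}. By regularity, $x$ and $y$ are at distance less than $2Qa$ from some points $x'$ and $y'$ of $Y'$. The map $x\mapsto x'$ is injective, and $0<d(x',y')<2\Lambda a$. If $x'\in Y$, then $y'\notin Y$, and $y'$ determines $x'$. Hence
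$$
\#\{x\in Z_a:|h(x)-s|\le a\}\le2\,\#(Y'\setminus Y)\le2\big(\nu(X_s,Qa)-\nu(X_s,4\Lambda a)\big).
$$
Summing over $a$ and $s$ gives $\sum_aa\,\#Z_a\le2\log_2(4\Lambda/Q)\,\#X$.
\end{proof}

Let $E_a$ be the set of all $x\in X$ for which some $y\in X$ satisfies \eqref{eq:partner} with $\Lambda=8Q$. No regularity is required here.

\begin{lemma}\label{le:packing}
For fixed $\sigma>0$ we have $\sum_aa\,\nu(E_a,\sigma a)=O(L)$.
\end{lemma}

\begin{proof}
First let $\sigma=20Q$. If the points $x$ form a $20Qa$-separated subset of $E_a$, the corresponding points $y$ are distinct and $4Qa$-separated. For each pair, $x\in\Sigma_a$, or $y\in\Sigma_a$, or $x\in R_a^{8Q}$. So the claim follows from Lemmas \ref{le:singular} and \ref{le:regular}.

In general we may assume that $\sigma=4Q/P$, where $P$ is a power of two. The terms with $a<P$ contribute at most $P\,\#X$. For $a\ge P$ put $b=a/P$, and let $Z\subset E_a$ be $4Qb$-separated. Cover $E_a$ by $\nu(E_a,20Qa)$ balls of radius $20Qa$, and split each ball into at most $40QP+2$ parts according to the value of $\lfloor h/b\rfloor$. If two $b$-regular points of $Z$ lie in one part, both belong to $R_b^{64QP}$. Therefore
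$$
\#Z\le\nu(\Sigma_b,4Qb)+\nu(R_b^{64QP},4Qb)+(40QP+2)\,\nu(E_a,20Qa).
$$
Multiply by $a=Pb$ and sum.
\end{proof}

\begin{thm}\label{thm:sufficient}
A graph of finite Assouad--Nagata dimension which admits a height function has bounded order ratio.
\end{thm}

\begin{proof}
Take the order $T$ from Proposition \ref{prop:order} with $\eta=1/(8Q)$. A finite set with $l_{\opt}=L$ is contained in the vertex set $X$ of a walk of length $L$. So it suffices to prove that $l_T(X)=O(L)$.

Consider the pairs $x<_Ty$ of consecutive points of $X$. By property (a), each of them is either an ascent or is \emph{shallow}, meaning that $|h(y)-h(x)|<\eta\,d(x,y)$. Let $l_1$ and $l_2$ be the total lengths of the ascents and of the shallow pairs. The increments of $h$ add up to at most $L$, so $\eta l_1-\eta l_2\le L$. It remains to bound $l_2$.

Pairs of length less than $4Q$ contribute at most $4QL$. A shallow pair $(x,y)$ with length in $[4Qa,8Qa)$ has $x\in E_a$. Choose $j$ with $\lambda^j\le a<\lambda^{j+1}$. By (b), $x$ is the last point of $X$ in its member of $\mathcal P_j$. So the number of such pairs is at most the number of members of $\mathcal P_j$ which meet $E_a$. For $\sigma=1/(2\lambda^2)$, the set $E_a$ is covered by $\nu(E_a,\sigma a)$ sets of diameter at most $\lambda^{j-1}$. By (c) and Lemma \ref{le:packing},
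$$
l_2\le4QL+8QN\sum_aa\,\nu(E_a,\sigma a)=O(L).\qedhere
$$
\end{proof}

\section{The plane and nilpotent groups}\label{sec:lower}

Let $N$ be a simply connected free nilpotent Lie group on two generators, of any step. We identify the span of the two generators of its Lie algebra with the Euclidean plane, and call the elements $\exp v$, $v\in\R^2$, \emph{horizontal}. Every element of $N$ is a product of horizontal ones. Let $\pi:N\to\R^2$ be the homomorphism with $\pi(\exp v)=v$, and for $t>0$ let $\Delta_t$ be the automorphism with $\Delta_t(\exp v)=\exp(tv)$.

We use the left-invariant Carnot--Carath\'eodory metric $d_N$. It is proper, induces the usual topology, and is multiplied by $t$ under $\Delta_t$. The map $\pi$ is $1$-Lipschitz, and $d_N(1,\exp v)=|v|$. Balls $B(x,r)$ are open. We call the maps $y\mapsto x\Delta_t(y)$ \emph{similarities}. A reader interested only in the plane may take $N=\R^2$ and $\pi=\mathrm{id}$.

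Throughout this section $(M,T)$ is an ordered metric space with a map $F:N\to M$ such that, for some $C$ and all $x,y$,
\begin{equation}\label{eq:F}
C^{-1}|\pi(x)-\pi(y)|-C\le d(F(x),F(y))\le C\,d_N(x,y)+C.
\end{equation}
The idea of collecting backtracks of many scales along one line goes back to \cite{BG} and is used in \cite{HKL,Kr}. In the latter two papers the backtracks lie near the line, and visiting them has a cost. We find a positive proportion of them exactly on lines.

\subsection{Tame orders and bends}
Let $J_\pi$ denote the function $J$ for the pseudometric $|\pi(x)-\pi(y)|$. Given $\rho_0\ge0$ and $\psi:[1,\infty)\to\mathbb N$, an order on $N$ is \emph{$(\rho_0,\psi)$-tame} if
$$
J_\pi(B(x,R\rho),\rho)\le\psi(R)\qquad\text{for all }x\in N,\ R\ge1,\ \rho>\rho_0.
$$
This is a closed condition on the order. The pullback of such an order under a similarity of ratio $t$ is $(\rho_0/t,\psi)$-tame. The next lemma follows the counting argument of \cite[Section 3]{EM2}.

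\begin{lemma}\label{le:tame}
If $\OR_{M,T}(s)<s$ for some $s$, then a pullback of $T$ under $F$ is $(\rho_0,\psi)$-tame for some $\rho_0$ and $\psi$.
\end{lemma}

\begin{proof}
Take $E$ from Lemma \ref{le:snake}. Choose $\theta>0$ and $\rho_0$ so that $C^{-1}(1-2\theta)\rho-C>E(C\theta\rho+C)$ for $\rho>\rho_0$. The ball $B(x,R\rho)$ is covered by $n$ sets of diameter at most $\theta\rho$, where $n$ depends only on $R$. Among more than $sn^2$ successive jumps in this ball, $s+1$ go from one fixed set of the cover to another. By \eqref{eq:F}, the images of their endpoints contain a snake forbidden by Lemma \ref{le:snake}.
\end{proof}

We use the following case of Leibman's nilpotent polynomial Szemer\'edi theorem \cite{Le}. Let $U_1,\dots,U_m$ be invertible measure preserving transformations of a probability space which generate a nilpotent group. Let $g_1(n),\dots,g_l(n)$ be fixed words in $U_1^n,\dots,U_m^n$. If $A$ has positive measure, then so does $\bigcap_ig_i(n)^{-1}A$ for some $n\ge1$. For commuting transformations, which suffice for the plane, this is the theorem of Furstenberg and Katznelson.

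By a \emph{mean} we mean a finitely additive probability measure on all subsets of $N$ which is invariant under right translations. Means exist because $N$ is solvable. The next lemma is the usual correspondence principle, in a uniform form.

\begin{lemma}\label{le:recurrence}
For every finite $\Phi\subset N$ and $\alpha>0$ there is $K$ with the following property. If $\mu$ is a mean and $\mu(A)\ge\alpha$, then for some integer $1\le n\le K$
$$
\mu\{x:x\Delta_n(\Phi)\subset A\}\ge1/K.
$$
\end{lemma}

\begin{proof}
Write the elements of $\Phi$ as words in finitely many horizontal elements, and let $\Gamma$ be the group these generate. For $z\in\Phi$, the element $\Delta_n(z)$ is obtained by raising each letter to the power $n$. The map $x\mapsto(1_A(x\gamma))_{\gamma\in\Gamma}$ sends $\mu$ to a finitely additive measure on the clopen subsets of $\{0,1\}^\Gamma$, which extends to a shift-invariant Borel probability measure.

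Suppose that there is a counterexample $(\mu,A)$ for every $K$, and take a weak limit of the corresponding measures. For this limit the event $\{\omega(1)=1\}$ has measure at least $\alpha$, while $\{\omega=1\text{ on }\Delta_n(\Phi)\}$ has measure zero for every $n\ge1$. This contradicts Leibman's theorem.
\end{proof}

\begin{corol}\label{cor:gallai}
Let a non-empty open set $U\subset N$ be colored in two colors. For every finite $\Phi\subset N$ and $R>0$ there is a similarity $\varphi$ such that $\varphi(\Phi\cup B(1,R))\subset U$ and $\varphi(\Phi)$ is monochromatic.
\end{corol}

\begin{proof}
By Lemma \ref{le:recurrence}, every two-coloring of $N$ has a monochromatic similar copy of $\Phi$. By compactness, finitely many similarities $\varphi_1,\dots,\varphi_l$ serve all colorings. Choose a similarity $\varphi_0$ which maps the bounded set $\bigcup_i\varphi_i(\Phi\cup B(1,R))$ into $U$. One of the maps $\varphi_0\varphi_i$ is as required.
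\end{proof}

A \emph{bend} of an order on $N$ is a triple $xg^{-1},x,xg$, with $g\ne1$ horizontal, in which $x$ does not lie between the other two points. If there are no bends, then $t\mapsto x\exp(tv)$ is monotone on $\mathbb Q$ for all $x$ and $v\ne0$. The initial segments of such an order are analogous to the monotone sets of Cheeger and Kleiner \cite{CK1}.

\begin{lemma}[Tame orders have bends]\label{le:bend}
For all $\rho_0$ and $\psi$ there is a finite set $\Phi\subset N$ in which every $(\rho_0,\psi)$-tame order has a bend.
\end{lemma}

\begin{proof}
By compactness it suffices to show that every such order has a bend somewhere. Suppose that one does not. A limit of its pullbacks under $\Delta_n$, $n\to\infty$, is $(0,\psi)$-tame and has no bends. Among orders with these two properties, choose one which minimizes
$$
\kappa=\max_{x\in N,\ \rho>0}J_\pi(B(x,\rho),\rho).
$$

We claim that an initial segment $S$ of this order and its complement cannot both be dense in a non-empty open set $U$. Suppose they are, and let $B\subset U$ be a ball of radius $\rho$. As $\pi(B)$ has diameter $2\rho$, the set $B\setminus S$ contains a jump of length greater than $\rho$. It can be appended to any successive jumps in $B\cap S$. So $J_\pi(B\cap S,\rho)\le\kappa-1$, and likewise $J_\pi(B\setminus S,\rho)\le\kappa-1$. Color $U$ by membership in $S$, pull the order back under the similarities of Corollary \ref{cor:gallai}, and take a limit as $\Phi$ exhausts $N$ and $R\to\infty$. The limit is $(0,\psi)$-tame, has no bends, and has a smaller value of $\kappa$. This proves the claim.

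By Lemma \ref{le:pieces}, $B(1,3)$ splits into finitely many convex parts whose projections to $\R^2$ have diameter at most $1$. Apply the claim in turn to the initial segments generated by these parts. We obtain a ball $B\subset B(1,1)$ contained in a single part $I$. For $\theta$ in the unit circle $S^1$ let $v_\theta\in\R^2$ be the corresponding unit vector, and put
$$
\Omega=\{(x\exp(tv_\theta),\theta):x\in B,\ 1<t<2,\ \theta\in S^1\}.
$$
This is a connected open subset of $N\times S^1$. If $(y,\theta)\in\Omega$, then $y\in B(1,3)\setminus I$. So $y$ is either greater than all points of $I$ or smaller than all of them. Call this the \emph{sign} of $(y,\theta)$.

Consider on $\Omega$ the vector field $\partial_\theta$ and the field $Y$ which on $N\times\{\theta\}$ is the left-invariant field $v_\theta$. The sign is clearly constant along integral curves of $\partial_\theta$. For $Y$, let $(y,\theta)$ and $(y',\theta)$ be points of $\Omega$ with $y'=y\exp(\tau v_\theta)$, $\tau>0$. Write $y=x\exp(tv_\theta)$ with $x\in B$ and $t>0$. Since $B$ is open, we can choose $t$ to be a rational multiple of $\tau$. There are no bends, so $y$ and $y'$ lie on the same side of $x$, and their signs agree.

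The fields $Y$ and $[\partial_\theta,Y]$ span the horizontal plane at every point, so $\partial_\theta$ and $Y$ are bracket generating. By the Chow--Rashevskii theorem, any two points of $\Omega$ are joined within $\Omega$ by finitely many arcs of integral curves of these two fields. Hence the sign is constant. But for $x\in B$ and a unit vector $v$, the points $x\exp(\pm\frac32v)$ lie on opposite sides of $x$. This is a contradiction.
\end{proof}

\subsection{Summation over scales}
Let $y_1,\dots,y_k$ be distinct real numbers. An interval of indices has a \emph{$\rho$-turn} if it contains $i<j<l$ such that $y_j-y_i$ and $y_j-y_l$ are both at least $\rho$ or both at most $-\rho$.

\begin{lemma}\label{le:turns}
Suppose that for each $\rho\in2^{\Z}$ there are $b_\rho$ disjoint intervals of indices with a $\rho$-turn. Then $\sum_\rho\rho\,b_\rho\le2\sum_i|y_{i+1}-y_i|$.
\end{lemma}

\begin{proof}
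Let $p(j)$ be the largest $\rho\ge0$ for which there are $i\le j\le l$ with $y_j=\max(y_i,\dots,y_l)$ and $y_i,y_l\le y_j-\rho$. If $y_j-p(j)<c<y_j$, then $y_j$ is the maximum of a maximal run of terms greater than $c$, and this run is preceded by an upward crossing of the level $c$. Different $j$ give different runs. Integrating over $c$, we see that $\sum_jp(j)$ is at most the sum of the positive increments of the sequence.

An interval with a $\rho$-turn of the first kind contains an index with $p(j)\ge\rho$. So such intervals contribute at most $\sum_j\sum_{\rho\le p(j)}\rho\le2\sum_jp(j)$. Turns of the second kind are estimated in the same way by the negative increments.
\end{proof}

\begin{thm}\label{thm:lower}
If there is a map $F:N\to M$ satisfying \eqref{eq:F}, then for every order $T$ on $M$ there is $c>0$ such that $\OR_{M,T}(k)\ge c\log k$ for all $k$.
\end{thm}

\begin{proof}
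If $\OR_{M,T}(k)=k$ for all $k$, there is nothing to prove. Otherwise order $N$ by a pullback of $T$. It is $(\rho_0,\psi)$-tame by Lemma \ref{le:tame}. Take $\Phi$ from Lemma \ref{le:bend}, and let $\mathcal V$ be the finite set of horizontal $g\ne1$ for which $\Phi$ contains a triple $zg^{-1},z,zg$. Fix a mean $\mu$. It is enough to consider the case when $k$ is a large power of two.

For $g\in\mathcal V$, number the points of each coset $x\langle g\rangle$ consecutively by integers, which we call \emph{positions}. Cut each coset into \emph{$g$-segments} of $k$ consecutive points. If $S$ is the set of first points of the segments, then $N$ is the disjoint union of the sets $Sg^i$, $0\le i<k$. So by right invariance, the $\mu$-integral of a bounded function is at most the supremum of its averages over $g$-segments.

Let $r$ be a power of two with $r_1\le r\le k$, where $r_1$ is a sufficiently large constant. All constants below are independent of $r$ and $k$.

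\smallskip
\emph{Pieces.} Consider successive jumps in a $g$-segment whose ends differ in position by more than $r$. Fix $R=2^ir<k$, $i\ge0$, and look at those for which the difference lies in $(R,2R]$. The ones which start among $R$ given consecutive points lie in a ball of radius $3R|\pi(g)|$, so by tameness there are at most $\psi(3)$ of them. Summing over $R$, there are at most $2\psi(3)k/r$ jumps in all. Put $C_1=2\psi(3)+1$. By Lemma \ref{le:pieces}, the segment splits into at most $C_1k/r$ convex \emph{pieces}, in each of which positions differ by at most $r$.

\smallskip
\emph{A coloring.} Cut the segments into \emph{windows} of $r$ consecutive points, and put $D=4C_1\#\mathcal V$. A piece meets at most two windows. So in each segment the proportion of windows meeting more than $D$ pieces is at most $1/(2\#\mathcal V)$. In each remaining window, number the pieces which meet it by integers from $1$ to $D$. Color each point of such a window by the number of its piece and by the parity of the window along the coset.

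The points which receive a color for every $g\in\mathcal V$ form a set of mean at least $1/2$. Hence there is a set $A$ with $\mu(A)\ge\alpha=\frac12(2D)^{-\#\mathcal V}$ on which all these colors are defined and constant. If two points of $A$ lie in one coset of $\langle g\rangle$ and their positions differ by at most $r$, then they lie in the same window, and so in the same piece.

\smallskip
\emph{Many pieces contain a bend.} Take $K$ from Lemma \ref{le:recurrence} for $\Phi$ and $\alpha$. We may assume that $K$ is a power of two and $r_1\ge K$. Apply the lemma to the mean $S\mapsto\mu(\Delta_{r/K}(S))$ and the set $\Delta_{K/r}(A)$. We obtain an integer $n\in[r/K,r]$ with
$$
\mu\{x:x\Delta_n(\Phi)\subset A\}\ge1/K.
$$
For each $x$ in this set, the pullback of our order under $y\mapsto x\Delta_n(y)$ is $(\rho_0,\psi)$-tame, so it has a bend in $\Phi$. Thus for some $z\in\Phi$ and $g\in\mathcal V$, the point $w=x\Delta_n(z)$ is the middle of a bend $wg^{-n},w,wg^n$ contained in $A$, and hence in one piece. Let $W_{g,r}$ be the union of the pieces of $g$-segments which contain a bend of this form. By right invariance,
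$$
\sum_{g\in\mathcal V}\mu(W_{g,r})\ge\frac1{K\,\#\Phi}.
$$

\smallskip
\emph{Choice of a segment.} Sum the last inequality over $r$. For some constant $c_1>0$ we find $g\in\mathcal V$ and a $g$-segment $\sigma$ with
$$
\sum_r\#(W_{g,r}\cap\sigma)\ge c_1k\log k.
$$
List the points of $\sigma$ in increasing order, and let $y_1,\dots,y_k$ be their positions. For fixed $r$, the pieces correspond to disjoint intervals of indices. Each piece has at most $2r$ points, and each piece in $W_{g,r}$ has an $(r/K)$-turn. Lemma \ref{le:turns} gives
$$
\sum_i|y_{i+1}-y_i|\ge\frac{c_1}{4K}\,k\log k.
$$
The set $X=F(\sigma)$ has at most $k$ points. By \eqref{eq:F},
$$
l_T(X)\ge\frac{c_1|\pi(g)|}{4KC}\,k\log k-Ck,\qquad l_{\opt}(X)\le C(|\pi(g)|+1)k.\qedhere
$$
\end{proof}

\begin{corol}\label{cor:plane}
For every order $T$ on $M=\Z^2$ or $M=[0,1]^2$ there is $c>0$ such that $\OR_{M,T}(k)\ge c\log k$ for all $k$.
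\end{corol}

\begin{proof}
For $\Z^2$ apply the theorem with $N=\R^2$. Given an order on the square, pull it back under the maps $x\mapsto(\frac12,\frac12)+x/n$ and take a limit. This is an order on $\Z^2$ whose order ratio function is not larger.
\end{proof}

\section{Hyperbolic spaces and solvable groups}\label{sec:applications}

\subsection{Hyperbolic graphs}
Fix a vertex $o$ of a graph $M$. Put $h(x)=d(o,x)$ and $(x|y)=\frac12(h(x)+h(y)-d(x,y))$. We use the definition of $\delta$-hyperbolicity by the inequality $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$. By repeated bisection it gives $(x_0|x_n)\ge\min_i(x_i|x_{i+1})-\delta\lceil\log_2n\rceil$. For a sequence satisfying \eqref{eq:horizontal}, it follows that
\begin{equation}\label{eq:hyp}
d(x_0,x_n)\le3\rho+2\delta\lceil\log_2n\rceil.
\end{equation}
So $h$ is a height function.

\begin{thm}\label{thm:hyp}
For a $\delta$-hyperbolic graph $M$, $\delta>0$, the following are equivalent:
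\begin{enumerate}
\item $M$ has bounded order ratio;
\item $M$ has finite Assouad--Nagata dimension;
\item $M$ has finite asymptotic dimension;
\item $M$ has an $(m,4\delta,D)$-cover for some $m$ and $D$.
\end{enumerate}
\end{thm}

\begin{proof}
Theorems \ref{thm:necessary} and \ref{thm:sufficient} give (1)$\Leftrightarrow$(2), and (2)$\Rightarrow$(3)$\Rightarrow$(4) is clear. For (4)$\Rightarrow$(2) we use the well-known argument with annuli, as in \cite{Roe}. It is enough to consider integers $r\ge1$. Put $k(x)=\lfloor h(x)/r\rfloor$, and choose a vertex $p(x)$ of height $\max\{0,(k(x)-1)r\}$ on a geodesic from $o$ to $x$.

If $k(x)=k(y)$ and $d(x,y)\le r$, then $(x|y)\ge h(p(x))$. Hence $(p(x)|p(y))\ge h(p(x))-2\delta$, that is, $d(p(x),p(y))\le4\delta$. Consider the sets $\{x:k(x)=k,\ p(x)\in U\}$, where $U$ runs over the cover in (4). Group them according to the parity of $k$ and the family of $U$. They form a $(2m,r,4r+D)$-cover.
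\end{proof}

A graph of bounded degree satisfies (4) with $D=0$, since its vertices can be colored in finitely many colors so that distinct vertices within distance $4\delta$ get different colors. So Theorem \ref{thm:hyp} contains \cite[Theorem B]{EM1}.

\subsection{Lie groups and polycyclic groups}
Connected Lie groups carry left-invariant Riemannian metrics. A virtually polycyclic group has a finite index subgroup which is a cocompact lattice in such a group. We need the following results.

Every connected Lie group is quasi-isometric to a closed connected group $G$ of real upper triangular matrices \cite[Lemma 6.7]{Co}. The exponential radical $E$ of $G$ is a closed connected normal subgroup, $G/E$ is simply connected and nilpotent, and the asymptotic cones of $G$ have covering dimension $\dim G/E$ \cite[Theorem 1.1]{Co}. On $E$, the metric $d_G$ agrees with $\log(1+d_E)$ up to multiplicative and additive constants, where $d_E$ is the intrinsic metric \cite{Os}. Finally, $G$ has finite Assouad--Nagata dimension \cite{HP}, and hence so does every graph quasi-isometric to it.

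\begin{thm}\label{thm:lie}
Let $M$ be a graph quasi-isometric to a connected Lie group. If the asymptotic cones of $M$ have dimension at most $1$, then $M$ has bounded order ratio. Otherwise every order $T$ satisfies $\OR_{M,T}(k)\ge c_T\log k$ with $c_T>0$, and some order satisfies $\OR_{M,T}(k)=O(\log k)$.
\end{thm}

\begin{proof}
Fix a quasi-isometry between $M$ and a group $G$ as above. If $\dim G/E=0$, then $M$ is bounded and the claim is trivial.

Suppose that $G/E=\R$, and let $h$ be the composition $M\to G\to\R$. Take a sequence satisfying \eqref{eq:horizontal}, map it to $G$, and translate it so that it starts at the identity. Its points are then within distance $O(\rho)$ of points $e_i\in E$. We have $d_G(e_i,e_{i+1})=O(\rho)$, so $d_E(e_0,e_n)\le n\exp(O(\rho))$, and $d_G(e_0,e_n)=O(\rho+\log n)$. Thus $h$ is a height function, and Theorem \ref{thm:sufficient} applies.

Suppose that $\dim G/E\ge2$. Then the abelianization of the nilpotent group $G/E$ has dimension at least $2$, so there is a continuous surjective homomorphism $p:G\to\R^2$. A Cartan subalgebra $\mathfrak h$ of the Lie algebra $\mathfrak g$ of $G$ is nilpotent, and $\mathfrak g=\mathfrak h+[\mathfrak g,\mathfrak g]$. Hence $\mathfrak h$ contains two elements which project to the standard basis of $\R^2$. They define a Lipschitz homomorphism $N\to G$ from a free nilpotent group, whose composition with $p$ is $\pi$. Composing it with the quasi-isometry $G\to M$ gives a map satisfying \eqref{eq:F}. The lower bound follows from Theorem \ref{thm:lower}. The upper bound holds in every space of finite Assouad--Nagata dimension \cite[Theorem I]{EM2}.
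\end{proof}

\subsection{Further examples and questions}

\begin{corol}\label{cor:groups}
The following groups have bounded order ratio:
\begin{enumerate}
\item lamplighter groups $(\bigoplus_{\Z}A)\rtimes\Z$ with $A$ finite;
\item $BS(p,q)=\langle a,t\mid ta^pt^{-1}=a^q\rangle$ with $p,q\ne0$ and $|p|\ne|q|$.
\end{enumerate}
\end{corol}

\begin{proof}
We check the assumptions of Theorem \ref{thm:sufficient} for the standard generators.

(1) The Assouad--Nagata dimension is finite by \cite{BDL}. Let $h$ be the position of the lamplighter. Along a sequence satisfying \eqref{eq:horizontal}, lamps change only in an interval of length $3\rho$ containing all the positions. So $f_h$ is bounded.

(2) The group acts on its Bass--Serre tree $\mathcal T$, with a vertex $v$ stabilized by $\langle a\rangle$. It also acts on the half-plane $\mathbb H^2$ by $a(x,y)=(x+1,y)$ and $t(x,y)=(\frac qpx,|\frac qp|y)$. The word length of $a^k$ is $O(\log(1+|k|))$ by the defining relation. The action on $\mathbb H^2$ gives the matching lower bound. By the normal form in HNN extensions, if $d(v,gv)\le\rho$, then $g$ is within distance $O(\rho)$ of some $a^k$.

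If such a $g$ also moves a base point of $\mathbb H^2$ by at most $\rho$, then $\log(1+|k|)=O(\rho)$, and $g$ has length $O(\rho)$. So the group embeds quasi-isometrically into $\mathcal T\times\mathbb H^2$, which has finite Assouad--Nagata dimension \cite{LS}.

Put $h(g)=d(v,gv)$, and take a sequence satisfying \eqref{eq:horizontal}. By \eqref{eq:hyp} with $\delta=0$, all the vertices $x_iv$ are within $3\rho$ of $x_0v$. So $x_i$ is within $O(\rho)$ of some $x_0a^{k_i}$, and $|k_{i+1}-k_i|\le\exp(O(\rho))$. Hence $d(x_0,x_n)=O(\rho+\log n)$.
\end{proof}

For groups acting properly and cocompactly on proper CAT(0) spaces, bounded order ratio is equivalent to hyperbolicity. Indeed, a non-hyperbolic group of this kind contains a quasi-isometrically embedded plane \cite[Theorem III.H.1.5]{BH}, so Theorem \ref{thm:lower} applies to it.

We do not obtain a characterization among all finitely generated groups. By Theorem \ref{thm:necessary}, only groups of finite Assouad--Nagata dimension need to be considered. Does every group with bounded order ratio admit a height function? Is it true for every group that either some order has bounded ratio, or all orders have at least logarithmic ratio? Theorem \ref{thm:necessary} also leaves open the question of \cite{EM2} whether a single inequality $\OR_{M,T}(s)<s$ already forces finite Assouad--Nagata dimension.

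\end{document}
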